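\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\Hor}{\mathcal F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
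\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\tr}{tr}

\title{Asymptotically optimal foams in symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Kelvin's problem for large cells, to first order in the dimension, in hyperbolic space and in every symmetric space of noncompact type.
Among invariant partitions into cells of finite volume, the least mean ratio of surface area to volume is $\sqrt2+o(1)$ times the Cheeger constant, and the ideal Poisson--Voronoi tessellation has the same asymptotic ratio.
The lower bound combines the Gaussian multi-bubble theorem with mass transport weighted by horofunctions.
It follows that every fundamental domain of a closed hyperbolic $n$-manifold has boundary area at least $(\sqrt2-o(1))(n-1)$ times its volume, and that this constant is sharp.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

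Kelvin's problem asks how to divide space into cells of a given volume with the least area of walls \cite{Kelvin}.
In Euclidean space the area per unit volume tends to zero as the cells grow.
In hyperbolic space $\Hyp^n$ it does not, because every set of finite volume has perimeter at least $n-1$ times its volume.
Large balls approach this ratio, but they do not fit together.
So there is a form of Kelvin's problem with no parameter: how much area per unit volume is needed to cut $\Hyp^n$ into pieces of finite volume?
As is usual for density problems in negative curvature \cite{BowenRadin}, we pose it for random partitions whose law is invariant under isometries.

The natural candidate is a Poisson--Voronoi tessellation of very low intensity.
As the intensity tends to zero, the nuclei escape to infinity and the cells converge to the \emph{ideal Poisson--Voronoi tessellation} \cite{Bhupatiraju,BCP,DCELU}.
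Budzinski, Curien and Petri used its small boundary length to bound the Cheeger constants of hyperbolic surfaces of large genus \cite{BCP}.
Fr\k{a}czyk, Mellick and Wilkens constructed it on symmetric spaces of higher rank \cite{FMW}.

In the hyperbolic plane this candidate is far from optimal.
Its cells have perimeter $4/\pi\approx1.273$ per unit area.
The trivalent tiling dual to the Farey triangulation has three segments of length $\frac12\log3$ in each ideal triangle, so its ratio is only $(3\log 3)/\pi\approx1.049$.
This is close to the bound $1$ for a single cell.

In high dimension, can a carefully designed foam still beat the random one by a constant factor?

We prove that it cannot, in any symmetric space of noncompact type.
No convexity, congruence or equality of volumes is assumed of the cells.

Let $X=G/K$ be a symmetric space of noncompact type and dimension $n$, where $G$ is the identity component of the isometry group and $K$ fixes a point $o$.
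Give $X$ the metric induced by the Killing form.
If $X$ is irreducible, this only fixes the scale, which plays no role in our ratios.
Let $h$ be the Cheeger constant of $X$, the infimum of $\per(C)/\vol(C)$ over sets of finite positive volume.
It equals the volume entropy, and $h=n-1$ for $\Hyp^n$ with curvature $-1$.

A \emph{foam} $\Omega$ is a random partition of $X$, up to null sets, into countably many cells of locally finite perimeter, whose law is invariant under $G$.
Its wall measure $\mu_\Omega=\frac12\sum_{C}\mathcal H^{n-1}|_{\partial^*C}$ counts each wall once.
By invariance $\E\mu_\Omega=\dens(\Omega)\vol$ for a number $\dens(\Omega)\in[0,\infty]$.
The \emph{isoperimetric ratio} of the foam is
\[
 Q(\Omega)=\frac{2\dens(\Omega)}{h}.
\]
When the cells have finite volume, $2\dens(\Omega)$ is the mean of $\per(C)/\vol(C)$ for the cell containing $o$, and so $Q(\Omega)\ge1$.

We call a foam \emph{amenable} if its cells can be marked with points of the Furstenberg boundary so that the law of the marked partition is still invariant.
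For $\Hyp^n$ this boundary is the sphere at infinity.
The class contains the ideal Poisson--Voronoi tessellation $\Omega_X$ and every foam with cells of finite volume.
Define
\begin{align*}
 \mathrm A(X)&=\inf\{Q(\Omega):\Omega\text{ is amenable}\},\\
 \mathrm F(X)&=\inf\{Q(\Omega):\text{the cells of $\Omega$ have finite volume}\},\\
 \mathrm B(X)&=\inf\{Q(\Omega):\text{the cells of $\Omega$ have uniformly bounded diameter}\}.
\end{align*}
Thus
\begin{equation}\label{eq:hierarchy}
 \mathrm A(X)\le\mathrm F(X)\le\mathrm B(X)
 \quad\text{and}\quad
 \mathrm A(X)\le Q(\Omega_X).
\end{equation}
Throughout, $\eps_n=n^{-1/2}(\log n)^{3/2}$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ such that every amenable foam $\Omega$ in every $n$-dimensional symmetric space $X$ of noncompact type satisfies
\begin{equation}\label{eq:lower}
 Q(\Omega)\ge\sqrt2\,(1-C_0\eps_n).
\end{equation}
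Moreover, $Q(\Omega_X)\le\sqrt2$ and $\mathrm B(X)\le\sqrt2$.
In particular, each of $\mathrm A(X)$, $\mathrm F(X)$, $\mathrm B(X)$ and $Q(\Omega_X)$ equals $\sqrt2+O(\eps_n)$, uniformly in $X$.
\end{theorem}

The theorem applies equally to real and complex hyperbolic spaces, to $\mathrm{SL}_m(\R)/\mathrm{SO}(m)$, and to products of many hyperbolic planes.
It does not identify the optimal foam in any fixed dimension.

\subsection{Ideas of the proof}

The factor $\sqrt2$ is the distance between two orthogonal unit vectors.
A wall of the ideal Poisson--Voronoi tessellation is a set where two horofunctions agree.
Their gradients have length $h$ and independent directions, and the density of walls is half the mean distance between them.
This gives the upper bound in Proposition~\ref{prop:ideal}.

For the lower bound, we look at the foam through a Gaussian of variance $\sigma^2=a/h^2$ in normal coordinates.
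In high dimension we can take $a$ large and still keep the exponential map almost isometric at typical points of this Gaussian.
The multi-bubble theorem of Milman and Neeman \cite{MN}, in the form given by Novaga and Song \cite{NS}, then bounds the visible area from below by roughly the square root of the entropy of the cell masses.
It remains to show that this entropy is at least about $a/2$.

There is no constraint on the size of the cells, so the entropy must come from the curvature.
The mark of a cell determines a horofunction, and a Gaussian step increases that function by about $a/2$.
H\"older's inequality bounds a power of the mass of the cell by an integral weighted with its own horofunction.
Mass transport exchanges the two ends of the step, and the sum of these integrals over all cells becomes a quantity that does not depend on the foam.
This is Proposition~\ref{prop:window}.

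To estimate that quantity in all symmetric spaces at once, we write the horofunction as the logarithm of a Jacobian in the adjoint representation.
Its derivatives along a geodesic are then controlled by commutators, and a matrix concentration inequality bounds the errors.
The classification of symmetric spaces is not used.

Section~\ref{sec:explicit} gives explicit bounds for $\Hyp^n$.
Section~\ref{sec:lattices} applies the theorem to fundamental domains and to hypersurfaces that cut a locally symmetric manifold into pieces with amenable fundamental group.

\subsection{Related work}

In Euclidean space Kelvin's problem is solved in the plane by the honeycomb theorem of Hales \cite{Hales}.
In three dimensions the best known foam is that of Weaire and Phelan \cite{WP}.
The closest result to ours is the theorem of Novaga and Song that the best convex lattice tile of $\R^n$ has $\sqrt2+o(1)$ times the surface area of a ball of the same volume \cite{NS}.
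We use their inequality \eqref{eq:NS} and their device of averaging it over the center of the Gaussian.
They conclude by rearranging a tile of fixed volume into a Euclidean ball, a step which is not available here.
A recent preprint extends the multi-bubble inequalities to manifolds with lower Ricci bounds of positive or zero sign \cite{LG}.

In the hyperbolic plane, Hirsch, Li, Petty and Xue proved that regular polygons with angles $2\pi/3$ are optimal among polygonal tiles of their area \cite{HLPX}.
Choe studied fundamental domains of least area in Riemannian three-manifolds \cite{Choe}, and Martelli, Novaga, Pluda and Riolo studied spines of least length on surfaces \cite{MNPR}.
In high dimension we know of no earlier lower bound that exceeds $Q\ge1$ by a fixed factor.
That bound is the continuous form of the threshold for finite clusters in invariant percolation, due to Benjamini, Lyons, Peres and Schramm \cite{BLPS}.

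The mass transport principle in hyperbolic space is due to Benjamini and Schramm \cite{BS}.
Bounding the $L^q$ norm of an averaging operator with powers of the Poisson kernel goes back to Herz \cite{Herz}.
The wall density of the ideal Poisson--Voronoi tessellation was computed for $\Hyp^2$ in \cite{BCP} and for $\Hyp^n$ by D'Achille, Curien, Enriquez, Lyons and \"Unel \cite{DCELU}.
We repeat the short computation in general rank.
The main new assertion of Theorem~\ref{thm:main} is the lower bound.

\section{The asymptotic isoperimetric ratio}\label{sec:asymptotic}

\subsection{Horofunctions}\label{sec:horo}

We recall some standard facts from \cite{HelgasonDG,HelgasonGGA}.
Let $\fg=\fk\oplus\fp$ be the Cartan decomposition and identify $T_oX$ with $\fp$.
Give $\fg$ the inner product equal to the Killing form on $\fp$ and to its negative on $\fk$, with $\fk\perp\fp$.
Then $\Ad(k)$ is orthogonal for $k\in K$, and $\ad v$ is symmetric for $v\in\fp$.
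We write $\|\cdot\|$ for the operator norm and $\Exp v=\exp(v)o$.
Since $\ad v$ exchanges $\fk$ and $\fp$,
\begin{equation}\label{eq:killing}
 \|\ad v\|_{\HS}^2=|v|^2
 \quad\text{and}\quad
 \tr_{\fp}(\ad v)^2=\tfrac12|v|^2 .
\end{equation}

Fix an Iwasawa decomposition $\fg=\fk\oplus\fa\oplus\fn$.
Let $\rho$ be half the sum of the positive roots, counted with multiplicity, so that $h=2|\rho|$.
Denote by $\alpha_1(v),\dots,\alpha_n(v)\ge0$ the square roots of the eigenvalues of $(\ad v)^2$ on $\fp$.
The singular values of the differential of $\Exp$ at $v$ are $\sinh\alpha_i(v)/\alpha_i(v)$.
If $H$ is the conjugate of $v$ in the closed positive Weyl chamber, then
\begin{equation}\label{eq:roots}
 \sum_{i=1}^n\alpha_i(v)=2\rho(H)\le h|v| .
\end{equation}

Let $\beta(go)$ be the logarithm of the factor by which $\Ad(g^{-1})$ multiplies volume on the subspace $\fn$.
This is well defined because $\Ad(K)$ is orthogonal.
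The function $\beta$ is invariant under $\exp\fn$, and $\beta(\Exp H)=-2\rho(H)$ for $H\in\fa$.
The formula for the Laplacian in horospherical coordinates gives
\begin{equation}\label{eq:beta}
 |\nabla\beta|=h
 \quad\text{and}\quad
 \Delta\beta=h^2 .
\end{equation}
In the upper half-space model of $\Hyp^n$ one has $\beta=-(n-1)\log x_n$.

Put $\beta_k(x)=\beta(k^{-1}x)$.
By a \emph{horofunction} we mean a member of
\[
 \Hor=\{\beta_k+t:k\in K,\ t\in\R\}.
\]
This family is invariant under $G$, and the compact quotient $\Hor/\R$ is the Furstenberg boundary.
Let $\nu$ be the image on $\Hor$ of the measure $e^t\,dk\,dt$, where $dk$ is Haar probability.
Since $e^{-\beta_k(x)}$ is the Poisson kernel, $\nu$ is invariant under $G$.
In particular, for every $x\in X$ and $t\in\R$,
\begin{equation}\label{eq:nu}
 \nu\{f:f(x)\le t\}=e^t\int_Ke^{-\beta_k(x)}\,dk=e^t .
\end{equation}

A foam with cells of finite volume is amenable.
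Indeed, in each cell independently, choose a uniform point $x$ and then a mark according to the restriction of $\nu$ to $\{f:f(x)\le0\}$.

We will need the classical symmetry of the spherical functions $\psi_s(x)=\int_Ke^{-s\beta_k(x)}\,dk$.
The identity
\[
 \int_{\{f(x)\le0\}}e^{-s(f(y)-f(x))}\,d\nu(f)
 =\int_Ke^{-(1-s)\beta_k(x)-s\beta_k(y)}\,dk
\]
shows that its right side is unchanged when an element of $G$ is applied to both $x$ and $y$.
Applying $\exp(-v)$ to the pair $(o,\Exp v)$ gives
\begin{equation}\label{eq:symmetry}
 \psi_s(\Exp v)=\psi_{1-s}(\Exp(-v)).
\end{equation}

\subsection{A Gaussian comparison for the foam}\label{sec:gaussian}

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function.
For a partition of $\R^n$ into sets of locally finite perimeter, let $P_\gamma$ be the area of its walls weighted by the standard Gaussian density, with each wall counted once.
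For $0<w\le1$, let $m(w)$ be the mean of a random variable with distribution function $\Phi^{1/w}$.
Note that $m(w)\ge0$.

Milman and Neeman proved that a translate of the regular simplicial partition minimizes $P_\gamma$ among partitions into at most $n+1$ cells of given Gaussian masses \cite{MN}.
The restriction on the number of cells disappears from the resulting lower bound after taking a product with another Gaussian space.
Novaga and Song compared the simplicial partition with a race of exponential clocks \cite[Section~2.1]{NS}.
They deduced that every partition of $\R^n$ into finitely many cells of positive Gaussian masses $w_i$ satisfies
\begin{equation}\label{eq:NS}
 \sqrt2\,P_\gamma\ge\sum_iw_i\,m(w_i).
\end{equation}
The same holds for countable partitions.
To see this, merge all but finitely many cells, which does not increase $P_\gamma$, and discard the nonnegative term of the merged cell.

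We convert \eqref{eq:NS} into a bound involving one power sum.
For $a>0$ write
\begin{equation}\label{eq:parameters}
 q=1+\frac4a,\qquad
 s=1-\frac1q=\frac4{a+4},\qquad
 c_a=e^2\,(3+4\sqrt a\,)^{4/a}.
\end{equation}

\begin{lemma}\label{lem:power}
For every $a>0$, every countable partition of $\R^n$ with Gaussian masses $w_i$ satisfies
\[
 \sqrt2\,P_\gamma\ge\frac{\sqrt a}{4}\Bigl(5-c_a\sum_iw_i^{\,q}\Bigr).
\]
\end{lemma}
\begin{proof}
Fix $0<w\le1$ and write $m=m(w)=y\sqrt a$.
By \eqref{eq:NS} it suffices to prove $4y\ge5-c_aw^{4/a}$.
We may assume $0\le y<5/4$.

If $M$ has distribution function $\Phi^{1/w}$, then $\E\log\Phi(M)=-w$.
As observed in \cite{NS}, concavity of $\log\Phi$ then gives $\Phi(m)\ge e^{-w}\ge1-w$.
The standard lower bound on the Mills ratio yields
\[
 w\ge1-\Phi(m)\ge\frac{\varphi(m)}{1+m}\ge\frac{e^{-ay^2/2}}{3+4\sqrt a}.
\]
Hence $c_aw^{4/a}\ge e^{2-2y^2}$.
The function $2-2y^2-\log(5-4y)$ has derivative $4(4y-1)(y-1)/(5-4y)$.
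It is positive at $y=0$ and vanishes at $y=1$, so it is nonnegative on $[0,5/4)$.
Thus $e^{2-2y^2}\ge5-4y$.
\end{proof}

A \emph{radial chart} is a diffeomorphism $\Psi:\fp\to X$ of the form $\Psi(z)=\Exp(r(|z|)z/|z|)$ with $r\ge0$.
Let $Z$ be a standard Gaussian vector in $\fp$ and define
\[
 \lambda(t)=\E\,e^{-t\beta(\Psi(Z))}=\E\,\psi_t(\Psi(Z)).
\]
Since $Z$ and $-Z$ have the same law, \eqref{eq:symmetry} gives $\lambda(t)=\lambda(1-t)$.

\begin{proposition}\label{prop:window}
For every amenable foam $\Omega$, every radial chart $\Psi$ and every $a>0$,
\begin{equation}\label{eq:window}
 \sqrt2\,\dens(\Omega)\;\E\|D\Psi(Z)\|
 \ge\frac{\sqrt a}{4}\bigl(5-c_a\lambda(s)^q\bigr).
\end{equation}
\end{proposition}
\begin{proof}
For $x=go$, let $p(x,\cdot)$ be the density of $g\Psi(Z)$ with respect to volume.
This kernel is invariant under every isometry of $X$.
It is symmetric, because the geodesic symmetry about the midpoint of $x$ and $y$ exchanges them.
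For any $f\in\Hor$, the function $f\circ g-f(x)$ is one of the $\beta_k$.
Therefore
\begin{equation}\label{eq:eigen}
 \int_Xp(x,y)\,e^{-t(f(y)-f(x))}\,dy=\lambda(t)
 \qquad\text{for all $x\in X$ and $f\in\Hor$}.
\end{equation}

Pull the foam back to $\fp$ by $\Psi$.
The preimage of a cell $C$ has Gaussian mass $w_C=\int_Cp(o,x)\,dx$.
Consider a wall element $d\mathcal H^{n-1}$ at $y=\Psi(z)$ with unit normal $\mathbf n$.
By the change of variables formula for perimeter \cite[Chapter~17]{Maggi}, its preimage has Gaussian area
\[
 p(o,y)\,|D\Psi(z)^{T}\mathbf n|\,d\mathcal H^{n-1}.
\]
We integrate against $\mu_\Omega$ and use $\E\mu_\Omega=\dens(\Omega)\vol$ to obtain
\[
 \E P_\gamma\le\dens(\Omega)\;\E\|D\Psi(Z)\| .
\]
By Lemma~\ref{lem:power} it remains to show that
\begin{equation}\label{eq:power-sum}
 \E\sum_Cw_C^{\,q}\le\lambda(s)^q .
\end{equation}

Let $f_C\in\Hor$ represent the mark of $C$.
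Only differences of its values will occur.
H\"older's inequality with exponents $1/s$ and $1/(1-s)=q$ gives
\[
 w_C\le
 \Bigl(\int_Xp(o,x)e^{-(1-s)(f_C(x)-f_C(o))}dx\Bigr)^{s}
 \Bigl(\int_Cp(o,x)e^{s(f_C(x)-f_C(o))}dx\Bigr)^{1-s}.
\]
The first integral is $\lambda(1-s)=\lambda(s)$ by \eqref{eq:eigen}.
Let $C(x)$ be the cell containing $x$ and define
\[
 \tau(x,y)=p(x,y)\,\E\exp\bigl(-s(f_{C(x)}(y)-f_{C(x)}(x))\bigr).
\]
Raise the bound on $w_C$ to the power $q$, sum over the cells and take expectations.
Since $sq=q-1$, this gives
\[
 \E\sum_Cw_C^{\,q}\le\lambda(s)^{q-1}\int_X\tau(x,o)\,dx .
\]
The marked foam is invariant, so $\tau(gx,gy)=\tau(x,y)$ for $g\in G$.
In particular $\tau(\Exp v,o)=\tau(o,\Exp(-v))$.
The map $\Exp v\mapsto\Exp(-v)$ preserves volume, and we obtain the mass transport identity
\[
 \int_X\tau(x,o)\,dx=\int_X\tau(o,y)\,dy .
\]
The right side involves only the mark of the cell at $o$, and it equals $\lambda(s)$ by \eqref{eq:eigen}.
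This proves \eqref{eq:power-sum}.
\end{proof}

\subsection{The uniform lower bound}\label{sec:lower}

We will apply Proposition~\ref{prop:window} to the chart $\Psi(z)=\Exp(\sigma z)$.
The first lemma shows that curvature is weak at the scale $1/h$.
All constants in this subsection are absolute.

\begin{lemma}\label{lem:matrix}
For every $t\ge0$,
\begin{equation}\label{eq:tail}
 \Prb(\|\ad Z\|\ge t)\le2n^2e^{-t^2/2}.
\end{equation}
For all sufficiently large $n$ we have $h^2\ge n/(192\log n)$.
\end{lemma}
\begin{proof}
Let $(e_i)$ and $(e_j')$ be orthonormal bases of $\fp$ and $\fk$.
The Casimir operator of the Killing form acts as the identity in the adjoint representation, so
\[
 \sum_i(\ad e_i)^2-\sum_j(\ad e_j')^2=I .
\]
Each $\ad e_j'$ is skew, hence $\|\sum_i(\ad e_i)^2\|\le1$.
For symmetric $d\times d$ matrices $S_i$ with $\|\sum S_i^2\|\le1$, the tail bound for Gaussian matrix series is $\Prb(\|\sum Z_iS_i\|\ge t)\le2de^{-t^2/2}$ \cite[Theorem~4.1]{Tropp}.
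Here $d=\dim\fg\le n(n+1)/2\le n^2$, which proves \eqref{eq:tail}.

For large $n$ there is consequently a vector $z\in\fp$ with $|z|^2\ge n/4$ and $\|\ad z\|^2\le12\log n$.
By \eqref{eq:killing} and \eqref{eq:roots},
\[
 \tfrac12|z|^2=\sum_i\alpha_i(z)^2\le\|\ad z\|\,h\,|z| .
\]
This gives the bound on $h$.
\end{proof}

The next lemma compares $\beta$ with its Taylor polynomial in normal coordinates.
Write
\[
 \ell(v)=\langle\nabla\beta(o),v\rangle
 \quad\text{and}\quad
 T(v)=\tfrac12\nabla^2\beta(o)(v,v).
\]

\begin{lemma}\label{lem:taylor}
For every $v\in\fp$ we have $0\le T(v)\le|v|^2/2$ and $\beta(\Exp v)\ge\ell(v)$.
If $\delta=\|\ad v\|\le1/4$, there is a number $b$ with $|b|\le\frac43\delta\,T(v)$ such that, for both signs,
\[
 \beta(\Exp(\pm v))\ge\pm(\ell(v)+b)+(1-4\delta^2)\,T(v).
\]
\end{lemma}
\begin{proof}
Let $S=-\ad v$ and $u(t)=\beta(\Exp(tv))$.
Thus $u(t)$ is the logarithm of the Jacobian of $e^{tS}$ on $\fn$.
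Let $P=P(t)$ be the orthogonal projection onto $e^{tS}\fn$, and let $W=[P,S]$.
Differentiation gives $u'=\tr(PS)$ and
\[
 P'=(I-P)SP+PS(I-P)=[P,W].
\]
Hence $\|P'\|\le\delta$, $\|P'\|_{\HS}=\|W\|_{\HS}$, and
\[
 u''=\tr(P'S)=\|W\|_{\HS}^2\le\|S\|_{\HS}^2=|v|^2 .
\]
Since $u(0)=0$, $u'(0)=\ell(v)$ and $u''(0)=2T(v)$, the first two assertions follow.

Next, $W'=[P',S]$ gives $\|W'\|_{\HS}\le2\delta\|W\|_{\HS}$.
Taking a commutator with $P$ does not increase the Hilbert--Schmidt norm, so $P''=[P',W]+[P,W']$ satisfies $\|P''\|_{\HS}\le4\delta\|W\|_{\HS}$.
Then $W''=[P'',S]$ satisfies $\|W''\|_{\HS}\le8\delta^2\|W\|_{\HS}$.
Therefore
\[
 |u'''|\le4\delta\,u''
 \quad\text{and}\quad
 u''''\ge-16\delta^2u'' .
\]
For $\delta\le1/4$, the first inequality gives $u''(t)\le e\,u''(0)$ on $[-1,1]$.
Apply Taylor's formula at $t=\pm1$ with $b=u'''(0)/6$.
The remainder is at least $-\frac{4e}3\delta^2T(v)\ge-4\delta^2T(v)$.
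\end{proof}

\begin{proof}[Proof of the lower bound \eqref{eq:lower}]
We may assume that $n$ is large, after increasing $C_0$.
Choose
\[
 a=\sqrt{n/\log n},\qquad
 \sigma=\sqrt a/h,\qquad
 \delta_0^2=12\sigma^2\log n,
\]
and let $\Psi(z)=\Exp(\sigma z)$.
By Lemma~\ref{lem:matrix}, each of $\delta_0^2$, $(\log a)/a$ and $1/h$ is $O(\eps_n)$.
In particular $\delta_0\le1/4$ and $c_a=e^2(1+O(\eps_n))$.

We first bound the distortion.
Since $\sinh x/x\le e^{x^2/6}$, we have $\|D\Psi(z)\|\le\sigma\exp(\sigma^2\|\ad z\|^2/6)$.
Integration of \eqref{eq:tail} gives $\E\exp(\|\ad Z\|^2/4)\le1+2n^2$.
By Jensen's inequality,
\begin{equation}\label{eq:distortion}
 \E\|D\Psi(Z)\|\le\sigma\,(1+2n^2)^{2\sigma^2/3}=\sigma\,(1+O(\eps_n)).
\end{equation}

We now bound $\lambda(s)$.
Write $\ell=\ell(\sigma Z)$ and $T=T(\sigma Z)$.
By \eqref{eq:beta}, the variable $\ell$ is centered Gaussian with variance $a$.
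In a suitable orthonormal basis, \eqref{eq:beta} and Lemma~\ref{lem:taylor} give
\[
 T=\sum_it_iZ_i^2
 \quad\text{with}\quad
 0\le t_i\le\frac{\sigma^2}2
 \quad\text{and}\quad
 \sum_it_i=\frac a2 .
\]
Let $\mathcal G$ be the event that $\sigma\|\ad Z\|\le\delta_0$ and $T\le a$.
It is symmetric under $Z\mapsto-Z$.
The variance of $T$ is at most $\sigma^2a/2$, so \eqref{eq:tail} and Chebyshev's inequality give $\Prb(\mathcal G^c)\le2n^{-4}+2/h^2$.
Since $\beta(\Psi(Z))\ge\ell$, the Cauchy--Schwarz inequality bounds the contribution of $\mathcal G^c$ to $\lambda(s)$ by
\[
 e^{s^2a}\,\Prb(\mathcal G^c)^{1/2}=O(\eps_n).
\]

On $\mathcal G$ we have $sT\le4$.
Lemma~\ref{lem:taylor} and the inequality $\cosh(x+y)\le e^{x^2+y^2}$ give
\begin{align*}
 \tfrac12\bigl(e^{-s\beta(\Psi(Z))}+e^{-s\beta(\Psi(-Z))}\bigr)
 &\le e^{-s(1-4\delta_0^2)T}\cosh\bigl(s(\ell+b)\bigr)\\
 &\le\exp\bigl(-sT+s^2\ell^2+48\delta_0^2\bigr).
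\end{align*}
Since $sa=4-O(1/a)$ and $\log(1+x)\ge x-x^2/2$ for $x\ge0$,
\begin{align*}
 \E e^{-2sT}&=\prod_i(1+4st_i)^{-1/2}\le e^{-sa+s^2\sigma^2a}=e^{-4}(1+O(1/a)),\\
 \E e^{2s^2\ell^2}&=(1-4s^2a)^{-1/2}=1+O(1/a).
\end{align*}
Another application of Cauchy--Schwarz now yields
\[
 \lambda(s)\le e^{-2}(1+O(\eps_n)).
\]
In particular $\lambda(s)^q\le\lambda(s)$, and $5-c_a\lambda(s)^q\ge4-O(\eps_n)$.
Substituting this and \eqref{eq:distortion} in \eqref{eq:window}, and using $\sqrt a=\sigma h$, we obtain
\[
 \sqrt2\,\dens(\Omega)\ge h\,(1-O(\eps_n)).
\]
This is \eqref{eq:lower}.
\end{proof}

\subsection{The matching upper bound}\label{sec:upper}

Take a Poisson process on $\Hor$ with intensity $\nu$, and assign each point of $X$ to the horofunction of the process that is smallest there.
This is the ideal Poisson--Voronoi tessellation $\Omega_X$ \cite{DCELU,FMW}.
Horofunctions are $h$-Lipschitz, so \eqref{eq:nu} shows that only finitely many cells meet a given bounded set.
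Each cell is marked by its own horofunction, and thus $\Omega_X$ is amenable.

\begin{proposition}\label{prop:ideal}
Let $U$ and $U'$ be independent copies of the unit vector $\nabla\beta_k(o)/h$, where $k$ is uniform in $K$.
Then
\[
 Q(\Omega_X)=\E|U-U'|\le\sqrt2 .
\]
\end{proposition}
\begin{proof}
By Sard's theorem, the set where two horofunctions of the process agree is almost surely a regular level set of their difference.
The part of it where a third one takes the same value almost surely has zero area.
By the Mecke formula \cite{LastPenrose} and \eqref{eq:nu}, for a bounded Borel set $B$,
\[
 \E\mu_{\Omega_X}(B)=\frac12\iint\int_{B\cap\{f=f'\}}
 \exp(-e^{f(x)})\,d\mathcal H^{n-1}(x)\,d\nu(f)\,d\nu(f').
\]
Write $f=\beta_k+t$ and $f'=\beta_{k'}+t'$.
Apply the coarea formula to the integral in $t'$, and then substitute $y=f(x)$ for $t$.
Since $\int_\R e^{2y}\exp(-e^y)\,dy=1$, the result is
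\[
 \frac12\int_B\iint|\nabla\beta_k(x)-\nabla\beta_{k'}(x)|\,
 e^{-\beta_k(x)}e^{-\beta_{k'}(x)}\,dk\,dk'\,dx .
\]
The density is continuous in $x$ and invariant, so it may be evaluated at $o$.
This gives $\dens(\Omega_X)=\frac h2\E|U-U'|$.
Finally, $\E|U-U'|^2=2-2|\E U|^2\le2$.
\end{proof}

To obtain bounded cells we use an ordinary Poisson--Voronoi tessellation and cut off its large cells.
The construction is local, so it also works on quotients of $X$.

\begin{proposition}\label{prop:bounded}
For every $X$ and $\eps>0$ there is $R\ge1$ with the following property.
Let $M$ be $X$ or a closed quotient of $X$ with injectivity radius greater than $R$.
Then there is a random closed set $\Sigma\subset M$, with isometry invariant law, such that every component of $M\setminus\Sigma$ lies in a ball of radius $R$ and
\[
 \E\,\mathcal H^{n-1}(\Sigma\cap B)\le\Bigl(\frac h{\sqrt2}+\eps\Bigr)\vol(B)
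\]
for every Borel set $B\subset M$.
\end{proposition}
\begin{proof}
Let $V(r)$ be the volume of a ball of radius $r$ in $X$.
In the unit direction $v$, the volume element in polar coordinates is
\[
 r^{n-1}\prod_i\frac{\sinh(r\alpha_i(v))}{r\alpha_i(v)}.
\]
By \eqref{eq:roots} its logarithmic derivative in $r$ is at most $h+(n-1)/r$.
Hence $V''\le(h+(n-1)/r)V'$, and integration gives
\begin{equation}\label{eq:growth}
 \limsup_{r\to\infty}V'(r)/V(r)\le h .
\end{equation}

Take a Poisson process of intensity $\eta$ in $M$, and let $d(x)$ be the distance from $x$ to the process.
Let $\Sigma_1$ be the set where $d(x)\le R$ and the nearest point is not unique.
The Mecke and coarea formulas bound its expected area per unit volume by
\[
 \frac{\eta^2}2\int_0^RV'(r)^2e^{-\eta V(r)}\,\E|U_r-U_r'|\,dr ,
\]
where $U_r$ and $U_r'$ are the directions from $o$ to two independent uniform points on the sphere of radius $r$.
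As before, $\E|U_r-U_r'|\le\sqrt2$.
The substitution $y=\eta V(r)$ gives the upper bound
\[
 \frac1{\sqrt2}\int_0^\infty\frac{V'(r)}{V(r)}\,ye^{-y}\,dy .
\]
Any bounded range of $r$ contributes $O(\eta^2)$.
By \eqref{eq:growth} we can therefore fix $\eta$ so that this bound is at most $h/\sqrt2+\eps/2$, whatever the value of $R$.

Let $\Sigma_2=\{d=R\}$.
Its expected area per unit volume is $\eta V'(R)e^{-\eta V(R)}$.
To divide the remaining region, drop unit balls on $M$ according to an independent Poisson process in space and time.
Let $\Sigma_3$ consist of the points of $\{d\ge R\}$ that lie on the boundary of one of these balls and in the interior of no earlier one.
Its expected area per unit volume is $e^{-\eta V(R)}V'(1)/V(1)$.
By \eqref{eq:growth}, the last two densities sum to less than $\eps/2$ when $R$ is large.

Every compact set is covered by the open unit balls after a finite time, so $\Sigma=\Sigma_1\cup\Sigma_2\cup\Sigma_3$ is closed.
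On a component of its complement, either $d<R$ and the nearest point is constant, or $d>R$ and the first covering ball is constant.
In both cases the component lies in a ball of radius $R$.
\end{proof}

If a closed set $\Sigma$ has locally finite area, the components of its complement have locally finite perimeter \cite[Proposition~3.62]{AFP}.
Their reduced boundaries lie in $\Sigma$.
A set has density $1/2$ at each point of its reduced boundary, so a point belongs to at most two of them.
The wall measure of this partition therefore satisfies
\begin{equation}\label{eq:walls}
 \mu\le\mathcal H^{n-1}|_\Sigma .
\end{equation}

\begin{proof}[Conclusion of the proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:bounded} with $M=X$ and \eqref{eq:walls} give $\mathrm B(X)\le\sqrt2$.
Proposition~\ref{prop:ideal} gives $Q(\Omega_X)\le\sqrt2$.
By \eqref{eq:hierarchy} and \eqref{eq:lower}, all four quantities lie between $\sqrt2(1-C_0\eps_n)$ and $\sqrt2$.
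\end{proof}

\section{Explicit bounds in hyperbolic space}\label{sec:explicit}

In this section $X=\Hyp^n$ has curvature $-1$, so $h=n-1$.
Propositions~\ref{prop:window} and~\ref{prop:ideal} do not depend on the scale of the metric.

\subsection{The lower bound}

For $0<a<(n-1)^2/2$ define
\[
 L_n(a)=
 \frac{5-c_a\Bigl(1+\dfrac{4a^2}{n(a+4)^2}\Bigr)^{-n(a+4)/(2a)}}
      {2\sqrt{1+\bigl(1-2a/(n-1)^2\bigr)^{-n/2}}},
\]
with $c_a$ as in \eqref{eq:parameters}.

\begin{theorem}\label{thm:explicit}
Every amenable foam $\Omega$ in $\Hyp^n$ satisfies $Q(\Omega)\ge L_n(a)$ for all such $a$.
In particular,
\[
 \mathrm A(\Hyp^n)\ge\sqrt2-O\Bigl(\sqrt{\frac{\log n}n}\,\Bigr).
\]
\end{theorem}
\begin{proof}
Let $\sigma=\sqrt a/(n-1)$ and use the radial chart defined by $\cosh r=e^{x/2}$, where $x=\sigma^2|z|^2$.
The squares of its tangential and radial singular values are
\[
 \sigma^2\,\frac{e^x-1}x
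 \quad\text{and}\quad
 \sigma^2\,\frac x{1-e^{-x}} .
\]
The first is the larger because $2\sinh(x/2)\ge x$, and it is at most $\sigma^2(1+e^x)/2$.
Hence
\begin{equation}\label{eq:hyp-distortion}
 \E\|D\Psi(Z)\|\le\sigma\sqrt{\frac{1+(1-2\sigma^2)^{-n/2}}2}.
\end{equation}

By \eqref{eq:beta}, the positive radial function $\psi_s$ satisfies $\Delta\psi_s=-cn\psi_s$ with $c=s(1-s)h^2/n$.
The function $\chi=(\cosh r)^{-c}$ satisfies
\[
 \Delta\chi=\bigl(-cn+c(c+1)\tanh^2r\bigr)\chi\ge-cn\chi .
\]
Thus $(\sinh r)^{n-1}(\chi'\psi_s-\chi\psi_s')$ is nondecreasing in $r$ and vanishes at $r=0$.
Since $\chi(0)=\psi_s(0)=1$, it follows that $\psi_s\le\chi$.
Our choice of chart turns this into a Gaussian integral,
\[
 \lambda(s)\le\E\,e^{-c\sigma^2|Z|^2/2}
 =\Bigl(1+\frac{4a^2}{n(a+4)^2}\Bigr)^{-n/2}.
\]
Substitute this and \eqref{eq:hyp-distortion} in \eqref{eq:window} to obtain the first assertion.
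For $2\le a\le n$ and large $n$ we have $L_n(a)=\sqrt2-O((\log a)/a+a/n)$.
The choice $a=\sqrt{n\log n}$ gives the second.
\end{proof}

For example, $L_{1000}(100)>1.28$ and $L_{10000}(400)>1.37$.

\subsection{The upper bound}

In $\Hyp^n$ the vector $U$ of Proposition~\ref{prop:ideal} is uniform on the unit sphere.
The mean chord length of the sphere gives
\[
 Q(\Omega_{\Hyp^n})=\frac{2^{n-1}\,\Gamma(n/2)^2}{\sqrt\pi\,\Gamma(n-1/2)}
 =\sqrt2\,\Bigl(1-\frac1{8n}+O(n^{-2})\Bigr).
\]
The values for $n=2$ and $n=3$ are $4/\pi$ and $4/3$.
Together with Theorem~\ref{thm:explicit}, this shows that no amenable foam in $\Hyp^{10000}$ saves as much as four percent of the area of the ideal Poisson--Voronoi tessellation.
In the plane the trivalent tiling saves more than seventeen percent.

\section{Fundamental domains of least area}\label{sec:lattices}

Let $\Gamma$ be a torsion-free lattice in $G$ and let $M=\Gamma\backslash X$.
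A \emph{fundamental domain} is a Borel set whose $\Gamma$-translates partition $X$ up to null sets.
It need not be connected.
A closed set $\Sigma\subset M$ is an \emph{amenable separator} if the fundamental group of each component of $M\setminus\Sigma$ has amenable image in $\Gamma$.
Every spine is an example.
We write $\area(\Sigma)=\mathcal H^{n-1}(\Sigma)$.

\begin{theorem}\label{thm:lattices}
Every fundamental domain $D$ and every amenable separator $\Sigma$ satisfy
\[
 \per(D)\ge(1-C_0\eps_n)\sqrt2\,h\vol(M)
 \quad\text{and}\quad
 \area(\Sigma)\ge(1-C_0\eps_n)\frac h{\sqrt2}\vol(M).
\]
Conversely, for every $\eps>0$ there is $R=R(X,\eps)$ such that every closed $M$ with injectivity radius greater than $R$ has a fundamental domain and an amenable separator with
\[
 \per(D)\le2\area(\Sigma)\le(\sqrt2\,h+2\eps)\vol(M).
\]
\end{theorem}
\begin{proof}
Let $g\Gamma$ be distributed according to the invariant probability measure on $G/\Gamma$.
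Translating a $\Gamma$-invariant partition by $g$ produces a foam.
Its density is the wall area in one period divided by $\vol(M)$.

If $D$ has finite perimeter, apply this to the partition $\{\gamma D:\gamma\in\Gamma\}$.
The cells have finite volume and the density is $\per(D)/(2\vol(M))$.
The first bound follows from \eqref{eq:lower}.

If $\Sigma$ has finite area, take as cells the components of the complement of its preimage in $X$.
By \eqref{eq:walls} the resulting foam has density at most $\area(\Sigma)/\vol(M)$.
The stabilizer in $\Gamma$ of a cell is amenable, so it preserves a probability measure on the compact space $\Hor/\R$.
Choose such a measure for one cell in each $\Gamma$-orbit and transport it to the other cells by $\Gamma$.
Mark the cells independently according to these measures.
The law of the marked partition is invariant under $\Gamma$, and its translate by $g$ is invariant under $G$.
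The foam is therefore amenable, and \eqref{eq:lower} gives the second bound.

For the converse, choose a realization $\Sigma$ in Proposition~\ref{prop:bounded} whose area is at most its mean.
Each component of $M\setminus\Sigma$ lies in an embedded ball, so its fundamental group has trivial image and it lifts isometrically to $X$.
The union of one lift of each component is a fundamental domain.
Its perimeter is at most $2\area(\Sigma)$ by \eqref{eq:walls}.
\end{proof}

By residual finiteness, every closed $M$ has finite covers of arbitrarily large injectivity radius.
Both constants in Theorem~\ref{thm:lattices} are therefore asymptotically sharp within each commensurability class of closed manifolds.

Two questions remain.
The upper and lower bounds of Section~\ref{sec:explicit} leave a gap in the second term.

\begin{question}
Is $\mathrm F(\Hyp^n)=\sqrt2-O(1/n)$?
\end{question}

In three dimensions the regular honeycomb $\{6,3,3\}$ has flat walls that meet according to Plateau's laws, and each of its cells is centered at a point at infinity.
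It is the analogue of the trivalent tiling of the plane.

\begin{question}
Does the honeycomb $\{6,3,3\}$ attain $\mathrm A(\Hyp^3)$?
\end{question}

\end{document}
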